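\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\qed}{\hfill$\blacksquare$}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Slope decompositions of overconvergent modular forms with wildly ramified character}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Abstract}

Kilford found the slopes of~$U_2$ on overconvergent cusp forms with a character of conductor~$4$ or~$8$, and Buzzard and Kilford extended this to the boundary annulus of weight space. We show that at all of these weights the eigenforms are an orthogonal basis of the whole space. We determine the radii of overconvergence for which this holds, locate the zeros of the eigenforms, and compute the module of congruences between the classical ones.

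We then allow any prime~$p$, any tame level and any character of conductor~$p^m$ with~$m\ge2$. Here $r$-overconvergent forms are defined for~$r<p^{2-m}/(p+1)$. We prove that every such form is the sum of its components of finite slope if and only if~$r\ge p^{1-m}/(p+1)$, with bounds independent of the weight.

\section{Introduction}

\begin{definition}
Let~$U$ be a compact operator on a Banach space over~$\C_p$, and normalise the valuation by~$v(p)=1$. The \emph{slopes} of~$U$ are the valuations of its nonzero eigenvalues, with multiplicity. The \emph{component of slope~$s$} of a vector~$h$ is its spectral projection~$h_s$ to the generalised eigenspaces of slope~$s$. The formal sum~$\sum_s h_s$ is the \emph{spectral expansion} of~$h$.
\end{definition}

Take first~$p=2$ and tame level~$1$. Let~$\kappa:\Z_2^\times\to\C_2^\times$ be a continuous even character, let~$w=\kappa(5)-1$, and let~$E_\kappa=1+\cdots$ be the $2$-adic Eisenstein series of weight~$\kappa$. Put~$f=\Delta(q^2)/\Delta(q)$. The space of $r$-overconvergent cusp forms is
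\[
S_\kappa(r)=\Big\{E_\kappa\sum_{i\ge1}c_if^i\;:\;|c_i|2^{12ri}\to0\Big\},
\]
with norm~$\max|c_i|2^{12ri}$. All radii~$r$ in this paper are rational.

Kilford~\cite{kilford} proved that the slopes of~$U_2$ are~$v(w),2v(w),3v(w),\ldots$ when~$\kappa(x)=x^k\chi(x)$ and~$\chi$ has conductor~$4$ or~$8$; in these cases~$v(w)$ is~$2$ or~$1$. Buzzard and Kilford~\cite{bk} proved the same whenever~$0<v(w)<3$. A list of slopes does not tell us how much of the space the eigenforms account for. Our first theorem diagonalises the operator completely.

\begin{theorem}
\label{basis}
Suppose that~$0<v(w)<3$, and let~$\phi_n=q+\cdots$ be the cuspidal eigenform of weight~$\kappa$ and slope~$nv(w)$.
\begin{enumerate}
\item Let~$0<r<v(w)/6$. Then~$\phi_1,\phi_2,\ldots$ is an orthogonal basis of~$S_\kappa(r)$ if and only if~$r\ge v(w)/12$.
\item The function~$\phi_n/E_\kappa$ has exactly~$n-1$ zeros, with multiplicity, in the region~$0<|f|<|w|^{-2}$. They all lie on the circle~$|f|=|w|^{-1}$.
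\end{enumerate}
\end{theorem}

Kilford deduced from his theorem that the classical spaces of conductor~$4$ and~$8$ have bases of eigenforms defined over~$\Q_2$. We obtain an integral version of this.

\begin{corollary}
\label{congruences}
Let~$k,m\ge2$, let~$\chi$ be primitive of conductor~$2^m$ with~$\chi(-1)=(-1)^k$, and put~$w=\chi(5)5^k-1$ and~$R=\Z_2[\chi]$. Let~$L$ be the lattice of forms in~$S_k(\Gamma_0(2^m),\chi)$ with Fourier coefficients in~$R$, let~$D$ be its rank, and let~$L'$ be the $R$-span of the normalised eigenforms. Then
\[
L/L'\cong R/(w)\oplus R/(w^2)\oplus\cdots\oplus R/(w^{D-1}).
\]
\end{corollary}

Our main result has no restriction on the prime or the tame level. Let~$N$ be prime to~$p$, let~$\chi$ be a primitive character of conductor~$p^m$, and put
\[
r_m=\frac{p^{2-m}}{p+1}.
\]
For~$0<r<r_m$, let~$M_k(r)$ be the space of $r$-overconvergent forms of weight~$k\in\Z$ and level~$\Gamma_1(Np^m)$ on which~$(\Z/p^m\Z)^\times$ acts through~$\chi$. Its definition and its norm are recalled in Definition~\ref{space}. We write~$U$ for~$U_p$.

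\begin{theorem}
\label{main}
Let~$p$ be any prime, let~$m\ge2$, and let~$0<r<r_m$.
\begin{enumerate}
\item Suppose that~$r\ge r_m/p$. There is a constant~$C$, depending only on~$p$, $N$, $\chi$ and~$r$, such that for every integer~$k$ and every~$h\in M_k(r)$ we have
\[
h=\sum_sh_s\quad\text{in }M_k(r),\qquad \|h\|\le\max_s\|h_s\|\le C\|h\|.
\]
Moreover, an interval of length~$1$ contains at most~$C$ slopes.
\item Suppose that~$r<r_m/p$ and~$M_k(r)\ne0$. Then~$M_k(r)$ contains a nonzero form whose spectral expansion is zero.
\end{enumerate}
\end{theorem}

Part~1 passes to closed $U$-stable subspaces, such as the cusp forms or the forms of tame level~$\Gamma_0(N)$. For conductors~$4$ and~$8$, both theorems give the ranges~$1/6\le r<1/3$ and~$1/12\le r<1/6$ respectively.

One would like Theorem~\ref{main} at every $p$-adic weight near the boundary of weight space. We prove this only for~$p=2$ and~$N=1$, in Theorem~\ref{basis}. Our method also does not apply to characters of conductor dividing~$p$.

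\section{Previous work}

The proof of Theorem~\ref{basis} starts from two results of Buzzard and Kilford. Let~$V$ be the operator~$q\mapsto q^p$. For~$p=2$, let~$E_2^*=1+24q+\cdots$ be the Eisenstein series of weight~$2$ and level~$2$, and put
\[
y=\frac{E_2^*/V(E_2^*)-1}{24}=q-20q^3+\cdots.
\]

\begin{theorem}[Buzzard--Kilford~\cite{bk}]
\label{bk-theorem}
There are~$b_{ij}\in\Z_2$, with~$8^{j-i}$ dividing~$b_{ij}$ for~$j\ge i$, such that~$E_\kappa/V(E_\kappa)=\sum_{i,j\ge0}b_{ij}w^iy^j$. If~$0<v(w)<3$, the slopes of~$U_2$ on overconvergent cusp forms of weight~$\kappa$ and tame level~$1$ are the numbers~$nv(w)$ for~$n\ge1$, each occurring once.
\end{theorem}

Roe~\cite{roe} treated~$p=3$. Slopes near the boundary in general level were described by Liu, Wan and Xiao~\cite{lwx} for definite quaternion algebras, and by Diao and Yao~\cite{dy} for modular curves. The ghost conjecture of Bergdall and Pollack~\cite{bp} predicts slopes at all weights. It was proved in generic cases by Liu, Truong, Xiao and Zhao~\cite{ltxz}; see L.~Wang~\cite{lwang} for non-generic cases. These are results about the characteristic power series of~$U$, which does not by itself decide whether spectral expansions converge.

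That question goes back to Gouv\^ea and Mazur~\cite{gm}. With trivial character at~$p$, convergence is conjectured for~$1/(p+1)<r<p/(p+1)$. Theorem~\ref{main} proves the counterpart of their conjecture for every wildly ramified character. The closest earlier theorem is the following.

\begin{theorem}[Loeffler~\cite{loeffler}]
For~$p=2$ and~$5/12<r<7/12$, the finite slope eigenfunctions, suitably scaled, are an orthonormal basis of the $r$-overconvergent cusp forms of weight~$0$ and tame level~$1$.
\end{theorem}

Its proof uses the explicit factorisation of~$U_2$ found by Buzzard and Calegari~\cite{bc}. For~$p\ge5$ and a character which is trivial or quadratic at~$p$, W.~Wang~\cite{wwang} has recently proved a nilpotence theorem for the common kernel of the finite slope projections.

\section{Overconvergent modular forms}

In this section we set up the geometry and reduce Theorem~\ref{main} to one estimate in each classical weight. Throughout, $m\ge2$, and~$C$ denotes a constant which depends only on~$p$, $N$, $\chi$ and~$r$ and may change from line to line. We put
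\[
\alpha=\frac1{p+1},\qquad\beta=\frac p{p+1}.
\]

Forms of tame level~$N$ are a closed $U$-stable subspace of the forms whose tame level is a given multiple of~$N$. For part~1 of Theorem~\ref{main} we may therefore assume that~$N\ge5$ and that the Hasse invariant lifts to a form~$A$ of weight~$p-1$ and level~$\Gamma_1(N)$. Indeed, we can use~$E_{p-1}$ if~$p\ge5$, the form~$E_2^*$ of level~$2$ if~$p=3$, and the form~$\sum q^{a^2+ab+b^2}$ of level~$3$ if~$p=2$.

Let~$X$ be the rigid curve~$X_1(Np^m)$ over~$\C_p$. We write its points as~$(E,Q)$, where~$Q$ has order~$p^m$. The level~$N$ structure is carried along by isogenies and is omitted from the notation. We measure the fibres of~$\omega^k$ using an integral invariant differential. At the cusps all definitions are made with Tate curves.

If~$H\subset E$ has order~$p$ and~$\pi:E\to E/H$ is the quotient map, then~$\pi^*$ multiplies norms on~$\omega$ by~$p^{-\deg H}$, for a number~$\deg H\in[0,1]$. The kernel of the dual isogeny has degree~$1-\deg H$. Put~$v(E)=\min(v(A(E)),\beta)$.

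\begin{theorem}[Katz--Lubin; see~\cite{katz}, Chapter~3, and~\cite{buzzard}, Section~3]
\label{canonical}
One subgroup of~$E$ of order~$p$ has degree~$1-v(E)$, and the other~$p$ have degree~$v(E)/p$. If~$v(E)<\beta$, the first is the canonical subgroup.
\end{theorem}

For~$x=(E,Q)$, let~$G_i$ be the subgroup of~$\langle Q\rangle$ of order~$p^i$. We define~$d_i(x)=\deg(G_i/G_{i-1})$ for~$1\le i\le m$, and write~$\delta=d_1$. Applying Theorem~\ref{canonical} to~$E/G_{i-1}$ gives
\begin{equation}
\label{chain}
d_i>\alpha\quad\Longrightarrow\quad1-d_{i-1}=(1-d_i)/p\qquad(2\le i\le m).
\end{equation}
Let~$X[a,b]$ be the region~$a\le\delta\le b$. It is an affinoid when~$a$ and~$b$ are rational and~$[a,b]\subsetneq[0,1]$. It is pulled back from level~$\Gamma_1(N)\cap\Gamma_0(p)$, where the region~$0<\delta<1$ is a disjoint union of annuli on which~$\delta$ is the valuation of a parameter.

Fix~$0<r<r_m$, put~$d=1-p^{m-1}r>\alpha$, and let~$Z_i$ be the affinoid~$\{d_i\ge d\}$. By~(\ref{chain}),
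\[
Z_m\subset Z_{m-1}\subset\cdots\subset Z_1=X[d,1].
\]
The smallest of these is the usual domain of $r$-overconvergent forms. It is the open and closed part of the region~$v(E)\le r$ on which~$Q$ generates the canonical subgroup of order~$p^m$.

\begin{definition}
\label{space}
We let~$M_k(r)=H^0(Z_m,\omega^k)^\chi$, with the norm~$\|h\|=\sup|h(x)|$ taken over the boundary~$d_m(x)=d$, where~$v(E)=r$. We let~$H_k=H^0(X,\omega^k)^\chi$ be the space of classical forms.
\end{definition}

For each fixed~$k$, this norm is equivalent to the supremum norm on~$Z_m$. This follows from the maximum principle, after writing the line bundle as a summand of a free module. The same holds for each~$Z_i$, $X[a,1]$ and~$X[0,a]$.

We now describe~$U$. Write~$x\to x'$ if~$x=(E,Q)$ and~$x'=(E/H,\pi Q)$ for a subgroup~$H\ne G_1$ of order~$p$. Given~$x$, there are~$p$ choices of~$H$. Given~$x'$, the isogeny~$\pi$ is determined, because its dual has kernel~$\langle p^{m-1}\pi Q\rangle$; there are then~$p$ choices of~$Q$, forming a coset of~$H$. We define
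\[
(Uh)(x)=\frac1p\sum_{x\to x'}\pi^*h(x'),\qquad(U'g)(x')=\sum_{x\to x'}(\pi^*)^{-1}g(x).
\]
If~$x\to x'$, then~$\deg H=1-\delta(x')$. Theorem~\ref{canonical} therefore gives
\begin{equation}
\label{step}
\delta(x')\le\beta\;\Longrightarrow\;\delta(x)=\delta(x')/p,\qquad\quad\delta(x)=\alpha\;\Longrightarrow\;\delta(x')=\beta.
\end{equation}

\begin{lemma}
\label{inverse}
The operators~$U$ and~$U'$ are inverse to each other on~$H_k$. For~$2\le i\le m$ they are inverse isomorphisms between~$H^0(Z_i,\omega^k)^\chi$ and~$H^0(Z_{i-1},\omega^k)^\chi$, and for the boundary norms we have~$\|U\|\cdot\|U'\|\le p$.
\end{lemma}

Multiplication by~$p$ identifies~$E/(H+G_i)$ with~$E/G_{i-1}$ for~$i\ge1$. Hence~$d_i(x')=d_{i-1}(x)$ for~$i\ge2$, and the maps have the stated domains. Since~$\chi$ is primitive and~$m\ge2$, we have~$\sum_{a\bmod p}\chi(1+ap^{m-1})=0$. Now
\[
(UU'g)(E,Q)=g(E,Q)+\frac1p\sum_{P\in E[p]\setminus G_1}g(E,Q+P),
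\]
and the sum over each coset of~$G_1$ is a multiple of this character sum. In the other order,
\[
(U'Uh)(E/H,\pi_HQ)=\frac1p\sum_{H'\ne G_1}\;\sum_{P\in H}(\pi_H^*)^{-1}\pi_{H'}^*h\big(E/H',\pi_{H'}(Q+P)\big).
\]
The term~$H'=H$ contributes~$h(E/H,\pi_HQ)$. If~$H'\ne H$, then~$\pi_{H'}(H)=\pi_{H'}(G_1)$, so the inner sum vanishes for the same reason as before.

By~(\ref{chain}), the function~$\delta(x')$ is constant on the boundary of~$Z_i$. There~$\pi^*$ multiplies norms on~$\omega^k$ by a constant~$\theta$, so~$\|U\|\le p\theta$ and~$\|U'\|\le\theta^{-1}$.\qed

\medskip

To compare different weights we use the form~$F=V(A)$. It is defined on all of~$X$ by~$F(x')=(\pi^*)^{-1}A(x)$ for~$x\to x'$, and it has level~$\Gamma_1(N)\cap\Gamma_0(p)$. By definition,
\begin{equation}
\label{trick}
U(F^\ell h)=A^\ell Uh,\qquad U'(A^\ell g)=F^\ell U'g.
\end{equation}

\begin{lemma}
\label{units}
We have~$|F|=p^{p-1-p\delta}$ where~$\delta<\beta$, and~$|F|\le p^{p-1-p\delta}$ where~$\delta=\beta$. Put~$u=A/(p^{p-1}F)$. Then
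\[
\sup_{X[0,\alpha/p]}|u-1|<1,\qquad\sup_{Z_m}|F/A-1|<1.
\]
\end{lemma}

We have~$|F(x')|=p^{(p-1)(1-\delta(x'))}|A(E)|$, and~$E$ has a subgroup of degree~$1-\delta(x')$. By Theorem~\ref{canonical}, the number~$v(E)$ is~$\delta(x')$ if~$\delta(x')\le\beta$, and is~$p(1-\delta(x'))$ otherwise. This proves the first statement. It also shows that~$|F/A|=1$ where~$\delta>\beta$, and that~$|u|=1$ where~$\delta<\alpha$.

The Hasse invariant is compatible with \'etale isogenies. If~$\delta(x')=1$ then~$\pi$ is \'etale, so~$F/A\equiv1\bmod p$ at~$x'$. If~$\delta(x')=0$ then the dual of~$\pi$ is \'etale, so~$u\equiv1\bmod p$ at~$x'$.

On each supersingular annulus, $\log\sup_{\delta=a}|F/A-1|$ is a convex function of~$a\in(\beta,1)$. It is nowhere positive, and by continuity it is negative near~$1$. It is therefore negative throughout, and~$\sup_{X[a,1]}|F/A-1|<1$ for every~$a>\beta$. Because~$m\ge2$ we have~$r<\alpha$, so this applies to~$X[1-r,1]\supset Z_m$. The argument for~$u$ is the same, on the interval~$(0,\alpha)$.\qed

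\medskip

In particular, $u^\ell$ and~$(F/A)^\ell$ are defined on these affinoids for~$\ell\in\Z_p$, and are continuous in~$\ell$ for the supremum norm.

Next we recall some spectral theory from Serre~\cite{serre}. Let~$T$ be a compact operator on a Banach space of countable type. The projector~$P_s$ onto the part of slope less than~$s$ has finite rank. If~$s$ is rational and is not a slope, then on the circle~$|t|=p^s$ there is a convergent Laurent expansion
\[
(1-tT)^{-1}=\sum_{i\ge0}t^iT^i(1-P_s)-\sum_{i\ge1}t^{-i}T^{-i}P_s.
\]
Let~$\rho(T,s)$ be the larger of~$1$ and~$\sup_{|t|=p^s}\|(1-tT)^{-1}\|$. It is finite, and Cauchy's inequalities give
\begin{equation}
\label{cauchy}
\|P_s\|\le\rho(T,s),\qquad\|T(1-P_s)\|\le p^{-s}\rho(T,s).
\end{equation}

\begin{lemma}
\label{perturb}
Let~$\rho=\rho(T,s)$, and let~$T_1$ be compact. Suppose either that~$\|T_1-T\|<p^{-s}\rho^{-2}$, or that~$T_1=T(1+\varepsilon)$ with~$\|\varepsilon\|<\rho^{-2}$. Then~$s$ is not a slope of~$T_1$, we have~$\rho(T_1,s)\le\rho$, and~$T$ and~$T_1$ have the same number of slopes less than~$s$.
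\end{lemma}

Write~$1-tT_1=(1-tT)(1-K_t)$. In the first case~$K_t=(1-tT)^{-1}t(T_1-T)$, and in the second~$K_t=((1-tT)^{-1}-1)\varepsilon$. In both cases~$\sup_t\|K_t\|<\rho^{-1}$ on the circle. So~$1-tT_1$ is invertible there, and the difference of the two resolvents has supremum norm less than~$1$. Taking constant terms, the two projectors differ by an operator of norm less than~$1$, so they have the same rank.\qed

\medskip

The estimate that we need concerns the top of the range of classical slopes. It will be proved in the next section.

\begin{theorem}
\label{resolvent}
Let~$r_m/p\le r<r_m$. There is a constant~$C_0$ with the following property. For every~$k\ge2$ there is a rational number~$s(k)\in[k-p,k-1]$, which is not a slope of~$U$ on~$M_k(r)$, such that
\[
\rho(U,s(k))\le C_0,\qquad|\rank P_{s(k)}-\dim H_k|\le C_0.
\]
\end{theorem}

Let us deduce part~1 of Theorem~\ref{main}. By Lemma~\ref{units}, we can choose~$e\ge2$ such that~$\sup_{Z_m}|(F/A)^\ell-1|<C_0^{-2}$ whenever~$p^e$ divides~$\ell$. Put~$b=p^e(p-1)$.

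Let~$k$ be any integer, and let~$k'=k+\ell(p-1)\ge2$ be congruent to~$k$ modulo~$b$. Multiplication by~$A^\ell$ is an isomorphism from~$M_k(r)$ to~$M_{k'}(r)$ which multiplies all norms by the same number. By~(\ref{trick}), it carries~$U$ to~$U\circ(F/A)^\ell$. Lemma~\ref{perturb} now shows that, \emph{in weight~$k$},
\[
\rho(U,s(k'))\le C_0,\qquad|\rank P_{s(k')}-\dim H_{k'}|\le C_0.
\]

As~$k'$ varies, the numbers~$s(k')$ form a sequence~$0\le s_1<s_2<\cdots$ tending to infinity, whose first term and gaps are at most~$b+p$. Put~$\Pi_n=P_{s_n}$ for~$n\ge1$, and put~$s_0=0$ and~$\Pi_0=0$. By Riemann--Roch, $\dim H_{k'+b}-\dim H_{k'}$ is bounded. Using~(\ref{cauchy}), we find that for all~$n\ge0$
\begin{equation}
\label{blocks}
\|\Pi_n\|\le C,\qquad\|U(1-\Pi_n)\|\le Cp^{-s_n},\qquad\rank(\Pi_{n+1}-\Pi_n)\le C.
\end{equation}
For~$n=0$, the bound on~$\|U\|$ comes from the comparison with one of the finitely many weights~$2\le k'\le b+1$. The last inequality in~(\ref{blocks}) bounds the number of slopes in an interval of length~$1$.

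Now let~$s\in[s_n,s_{n+1}]$ be rational and not a slope, and let~$|t|=p^s$. On the image of~$\Pi_{n+1}-\Pi_n$, which has bounded dimension, the operator~$1-tU$ has bounded norm. Its determinant there has absolute value~$\prod_\lambda\max(1,|t\lambda|)\ge1$. By the Cayley--Hamilton theorem its inverse has bounded norm. Applying~(\ref{cauchy}) to this block and using~(\ref{blocks}), we obtain
\[
\|P_s\|\le C,\qquad\|(1-P_s)U\|=\|(1-P_s)(1-\Pi_n)U\|\le Cp^{-s}.
\]
As all slopes are non-negative, this gives~$\|h_s\|\le C\|h\|$ for every slope~$s$. It also shows that~$P_sh\to h$ as~$s\to\infty$, for all~$h$ in the closure of the image of~$U$.

It remains to see that this image is dense. In~$X_1(N)$, the complement of the region~$v(E)\le r$ is a union of discs, each containing a zero of~$A$. By Runge's theorem, the algebraic functions on the affine curve~$A\ne0$ are dense in the functions on this region. The same is then true for sections of any coherent sheaf, in particular for the direct image of~$\omega^k$ from~$X$. Since~$Z_m$ is open and closed in the preimage of the region, the forms~$c/A^\ell$ with~$c\in H_{k+\ell(p-1)}$ are dense in~$M_k(r)$. They extend to~$Z_{m-1}$, where~$A$ has no zeros, so they lie in the image of~$U$ by Lemma~\ref{inverse}. Hence~$h=\sum h_s$ for all~$h$, and~$\|h\|\le\max\|h_s\|$ by the ultrametric inequality.

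For part~2 we work at the original tame level. If~$pr<r_m$, the theory of the canonical subgroup gives maps~$U:M_k(r)\to M_k(pr)$ and~$V:M_k(pr)\to M_k(r)$ with~$UV=1$. Take~$g\ne0$ in~$M_k(r)$. The orders of vanishing of~$g$ and~$g\Delta(q^p)/\Delta(q)$ at~$\infty$ differ by~$p-1$, so one of these forms, say~$h$, has order prime to~$p$. Then~$h-VUh$ is nonzero and is killed by~$U$, so all of its components vanish.\qed

\section{A bound for the resolvent}

We now prove Theorem~\ref{resolvent}. The idea is that, after scaling, $U$ on the non-classical quotient and~$U^{-1}$ on the classical forms are both governed by compact families of operators in one fixed weight.

The hypothesis on~$r$ says that~$\alpha<d\le\beta$. For rational~$0<a<1$, let~$B_k^+(a)$, $B_k^-(a)$ and~$B_k^0(a)$ be the spaces of sections of~$\omega^k$ with character~$\chi$ on~$X[a,1]$, $X[0,a]$ and~$X[a,a]$. By~(\ref{step}), for~$a\le\beta$ we have maps
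\[
U:B_k^+(a)\to B_k^+(a/p),\qquad U':B_k^-(a/p)\to B_k^-(a).
\]
By Lemma~\ref{inverse}, the map~$U^{m-1}$ is an isomorphism from~$M_k(r)$ to~$B_k^+(d)$ which commutes with~$U$. The product of its norm and the norm of its inverse is at most~$p^{m-1}$. It is therefore enough to prove the theorem for~$B_k^+(d)$ with its boundary norm.

Write~$k=k_0+\ell(p-1)$ with~$2\le k_0\le p$ and~$\ell\ge0$. We may fix~$k_0$. In weight~$k$ we put
\[
T=p^{-\ell(p-1)}U,\qquad T'=p^{\ell(p-1)}U',\qquad\|h\|_a=p^{-\ell(p-1-pa)}\sup_{\delta(x)=a}|h(x)|
\]
for~$0<a\le\beta$; in weight~$k_0$ the last formula is used with~$\ell=0$. By Lemma~\ref{units}, multiplication by~$F^\ell$ preserves~$\|\cdot\|_a$ for~$a<\beta$, and does not increase~$\|\cdot\|_\beta$. Only finitely many values of~$a$ will occur below.

The maximum principle in the fixed weight~$k_0$, applied to~$g$ and to~$c/F^\ell$, gives
\begin{align}
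\|F^\ell g\|_{a'}&\le C\|g\|_a&&\text{for }g\in B_{k_0}^+(a),\quad a\le a'\le\beta,\label{high}\\
\|c\|_{a'}&\le C\|c\|_a&&\text{for }c\in H_k,\quad a'\le a<\beta.\label{low}
\end{align}
Suppose that~$x\to x'$ and~$\delta(x')=a\le\beta$, so that~$\delta(x)=a/p$. With the scaling factors above, the map~$p^{-\ell(p-1)}\pi^*$ multiplies norms by~$p$ to the power
\[
\ell(p-1)-k(1-a)-\ell(p-1-a)+\ell(p-1-pa)=-k_0(1-a).
\]
This does not depend on~$\ell$. Together with~(\ref{step}), it shows that
\begin{equation}
\label{size}
\|Th\|_\alpha\le C\|h\|_\beta\quad(h\in B_k^+(\beta)),\qquad\|T'c\|_d\le C\|c\|_{d/p}\quad(c\in H_k).
\end{equation}

Since~$H^1(X,\omega^{k_0})=0$, the sum map~$B_{k_0}^+(a)\oplus B_{k_0}^-(a)\to B_{k_0}^0(a)$ is surjective. Its kernel has finite dimension, so it has a continuous linear section. Let~$\sigma_a:B_{k_0}^0(a)\to B_{k_0}^+(a)$ be the first component of this section. For~$a<\beta$ and~$h\in B_k^+(a)$, put~$g=\sigma_a(h/F^\ell)$. Then~$h/F^\ell-g$ extends from~$X[a,a]$ to~$X[0,a]$, so~$h-F^\ell g$ extends to all of~$X$. We have found a decomposition
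\begin{equation}
\label{split}
h=c+F^\ell g,\qquad c\in H_k,\quad g\in B_{k_0}^+(a),\quad\max(\|c\|_a,\|g\|_a)\le C\|h\|_a.
\end{equation}

For~$\ell\in\Z_p$, define operators~$S_\ell$ on~$B_{k_0}^+(\alpha)$ and~$W_\ell$ on~$B_{k_0}^-(\alpha)$ by
\[
S_\ell g=\sigma_{\alpha/p}(u^\ell Ug),\qquad W_\ell g=U'(u^{-\ell}g).
\]
They are compact, since they involve restriction from~$X[\alpha/p,1]$ to~$X[\alpha,1]$ and from~$X[0,\alpha]$ to~$X[0,\alpha/p]$ respectively. By Lemma~\ref{units}, they are continuous in~$\ell$ for the operator norm. For integers~$\ell\ge0$, the identities~(\ref{trick}) and the construction of~(\ref{split}) at~$a=\alpha/p$ give
\begin{align}
T(F^\ell g)&\equiv F^\ell S_\ell g\pmod{H_k}&&\text{for }g\in B_{k_0}^+(\alpha),\label{quotient}\\
T'(F^\ell g)&=F^\ell W_\ell g&&\text{for }g\in B_{k_0}^-(\alpha).\label{classical}
\end{align}

For each~$\ell_0\in\Z_p$, choose a rational~$\eta\in[0,1]$ such that~$\eta$ is not a slope of~$S_{\ell_0}$ and~$-\eta$ is not a slope of~$W_{\ell_0}$. Lemma~\ref{perturb} applies to all~$\ell$ in a neighbourhood of~$\ell_0$, and finitely many of these neighbourhoods cover~$\Z_p$. So for every~$\ell$ there is a rational~$\eta\in[0,1]$ with
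\begin{equation}
\label{compact}
\rho(S_\ell,\eta)\le C,\qquad\rho(W_\ell,-\eta)\le C,
\end{equation}
such that~$S_\ell$ has at most~$C$ slopes less than~$\eta$ and~$W_\ell$ has at most~$C$ slopes less than~$-\eta$. We take~$s(k)=\eta+\ell(p-1)$, which lies in~$[k-p,k-1]$.

Let~$|t|=p^\eta$. We must solve~$(1-tT)h^*=h$ with~$\|h^*\|_d\le C\|h\|_d$, and we do so in three steps.

\medskip

\emph{Step 1: if~$c\in H_k$, then~$c=(1-tT)c^*$ with~$c^*\in H_k$ and~$\|c^*\|_d\le C\|c\|_\alpha$.}
By~(\ref{classical}), the space~$F^{-\ell}H_k$ is a finite-dimensional $W_\ell$-stable subspace of~$B_{k_0}^-(\alpha)$. By~(\ref{compact}), there is~$c'\in H_k$ with~$(1-t^{-1}T')c'=c$ and~$\|c'\|_\alpha\le C\|c\|_\alpha$. Put~$c^*=-t^{-1}T'c'$. Since~$TT'=1$ on~$H_k$, we have~$(1-tT)c^*=c$. As~$d/p\le\alpha$, the estimates~(\ref{size}) and~(\ref{low}) give
\[
\|c^*\|_d\le C\|c'\|_{d/p}\le C\|c'\|_\alpha\le C\|c\|_\alpha.
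\]

\emph{Step 2: if~$h\in B_k^+(\alpha)$, then~$h=(1-tT)h^*$ with~$\|h^*\|_d\le C\|h\|_\alpha$.}
Write~$h=c+F^\ell g$ by~(\ref{split}) at~$a=\alpha$, and put~$h_1=F^\ell(1-tS_\ell)^{-1}g$. By~(\ref{compact}) and~(\ref{high}), the norms of~$h_1$ at~$\alpha$, $d$ and~$\beta$ are at most~$C\|h\|_\alpha$. The error~$h-(1-tT)h_1$ lies in~$H_k$ by~(\ref{quotient}), and its norm at~$\alpha$ is at most~$C\|h\|_\alpha$ by~(\ref{size}). We apply Step~1 to this error and add the result to~$h_1$.

\medskip

\emph{Step 3: if~$h\in B_k^+(d)$, then~$h=(1-tT)h^*$ with~$\|h^*\|_d\le C\|h\|_d$.}
If~$d<\beta$, write~$h=c+h_1$ with~$h_1=F^\ell g$, by~(\ref{split}) at~$a=d$. If~$d=\beta$, put~$c=0$ and~$h_1=h$. In either case~$\|c\|_\alpha$, $\|h_1\|_d$ and~$\|h_1\|_\beta$ are at most~$C\|h\|_d$, by~(\ref{low}) and~(\ref{high}). Hence, by~(\ref{size}), the error
\[
h-(1-tT)h_1=c+tTh_1
\]
lies in~$B_k^+(\alpha)$ and has norm at most~$C\|h\|_d$ at~$\alpha$. We apply Step~2 to it and add the result to~$h_1$.

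\medskip

Thus~$1-tT$ is surjective on~$B_k^+(d)$. As~$T$ is compact, it is bijective, and Step~3 bounds its inverse. This proves that~$\rho(U,s(k))\le C$.

Finally, we count the slopes of~$T$ which are less than~$\eta$. We may do this on~$B_k^+(\alpha)$, which contains the image of~$T$. The slopes of~$T$ on~$H_k$ greater than~$\eta$ give slopes of~$W_\ell$ less than~$-\eta$, by~(\ref{classical}), so there are at most~$C$ of them.

Multiplication by~$F^\ell$ induces a map from~$B_{k_0}^+(\alpha)/H_{k_0}$ to~$B_k^+(\alpha)/H_k$. It is surjective by~(\ref{split}), and injective because~$F$ has no zeros on~$X[0,\alpha]$. By~(\ref{quotient}), the operator~$S_\ell$ preserves~$H_{k_0}$ and corresponds to~$T$ on the quotients. So~$T$ has at most~$C$ slopes less than~$\eta$ on~$B_k^+(\alpha)/H_k$. The total therefore differs from~$\dim H_k$ by at most~$C$. This completes the proof of Theorem~\ref{resolvent}, and with it that of Theorem~\ref{main}.\qed

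\section{Matrices in tame level 1}

We return to~$p=2$ and~$N=1$, with~$0<v(w)<3$, to prove Theorem~\ref{basis} and Corollary~\ref{congruences}. Let~$\OO$ be the ring of integers of~$\C_2$ and~$\mathfrak m$ its maximal ideal.

The function~$y$ is odd in~$q$, and there are standard identities on~$X_0(4)$, which can be checked on $q$-expansions:
\[
f=\frac{y+8y^2}{(1-8y)^2},\qquad y^2=V\Big(\frac f{1+64f}\Big).
\]
Put~$z=wy$, $Y=wf$ and~$\xi=8/w\in\mathfrak m$. Then
\[
Y=\frac{z+\xi z^2}{(1-\xi z)^2},\qquad U(z^{2i+1})=0,\qquad U(z^{2i})=\Big(\frac{wY}{1+\xi^2wY}\Big)^i.
\]
By Theorem~\ref{bk-theorem}, the function~$\Phi=E_\kappa/V(E_\kappa)$ has the form~$\sum_{i\ge0}\gamma_iz^i$ with~$\gamma_i\in\OO$ and~$\gamma_0=1$. We set~$\gamma_i=0$ for~$i<0$. Since~$U(E_\kappa h)=E_\kappa U(\Phi h)$, it follows that
\[
U(E_\kappa Y^j)=E_\kappa\sum_{i\ge1}w^ig_{ij}Y^i\qquad(j\ge1),
\]
where~$g_{ij}\in\OO$, $g_{ij}=0$ for~$j>2i$, and~$g_{ij}\equiv\gamma_{2i-j}\bmod\mathfrak m$. In particular, $U$ is compact on~$S_\kappa(r)$ for~$0<r<v(w)/6$, and its characteristic power series does not depend on~$r$.

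We need two families of minors to be units. Let~$\Delta_n=\det(g_{ij})_{1\le i,j\le n}$, with~$\Delta_0=1$. Expanding in principal minors, the coefficient of~$t^n$ in~$\det(1-tU)$ lies in~$\pm w^{n(n+1)/2}(\Delta_n+w\OO)$. By Theorem~\ref{bk-theorem} its valuation is~$v(w)n(n+1)/2$, so~$\Delta_n$ is a unit.

For~$n\ge2$, let~$\Delta_n'$ be the minor with rows~$1,\ldots,n-1$ and columns~$2,\ldots,n$. Modulo~$\mathfrak m$, its first row is~$(1,0,\ldots,0)$, and~$g_{i+1,j+2}\equiv g_{ij}$. Hence~$\Delta_n'\equiv\Delta_{n-2}$, and~$\Delta_n'$ is also a unit.

The forms~$E_\kappa Y^i$ are an orthonormal basis of~$S_\kappa(v(w)/12)$. Let~$E_\kappa\sum a_iY^i$ be an eigenform of norm~$1$ in this space, with eigenvalue~$\lambda$ of valuation~$nv(w)$. Then
\[
\lambda a_i=w^i\sum_jg_{ij}a_j.
\]
For~$i>n$ this gives~$a_i\in w^{i-n}\OO$. For~$i<n$ it then gives~$\sum_{j\le n}g_{ij}a_j\equiv0\bmod\mathfrak m$. So the reduction of~$(a_1,\ldots,a_n)$ is a nonzero vector killed by the first~$n-1$ rows. Its last entry is nonzero because~$\Delta_{n-1}$ is a unit, and for~$n\ge2$ its first entry is nonzero because~$\Delta_n'$ is a unit. Dividing by~$a_1$, we have shown that
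\begin{equation}
\label{shape}
w\phi_n=E_\kappa\sum_{i\ge1}a_{in}Y^i,
\end{equation}
where~$a_{in}\in\OO$, $a_{1n}=1$, $a_{nn}\in\OO^\times$, and~$a_{in}\in w^{i-n}\OO$ for~$i>n$.

The Newton polygon of~$\sum a_{in}Y^i$ is therefore horizontal from~$1$ to~$n$, and afterwards has slope at least~$v(w)$. This proves part~2 of Theorem~\ref{basis}.

Suppose that~$v(w)/12\le r<v(w)/6$. Choose~$c\in\C_2$ with~$|c|=|w|2^{12r}$, so that~$|c|\ge1$ and~$|wc|<1$. In the orthonormal basis~$E_\kappa(Y/c)^i$ of~$S_\kappa(r)$, the form~$c^{-n}w\phi_n$ has coordinates~$a_{in}c^{i-n}$. These are integral, and modulo~$wc$ they form an upper triangular matrix with units on the diagonal. The forms~$c^{-n}w\phi_n$ thus reduce to a basis of the unit ball modulo~$wc$. By successive approximation they are an orthonormal basis of~$S_\kappa(r)$.

If~$r<v(w)/12$, then~$|Y|<1$ on the disc~$|f|\le2^{12r}$. The series~$z/\Phi\in Y\OO[[Y]]$ converges there, so~$V(E_\kappa)z=E_\kappa z/\Phi$ is a nonzero element of~$S_\kappa(r)$. It is killed by~$U$, so the~$\phi_n$ cannot be a basis. This proves Theorem~\ref{basis}.\qed

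\medskip

For Corollary~\ref{congruences}, take~$\kappa(x)=x^k\chi(x)$, so that~$v(w)=2^{3-m}$. As in~\cite{kilford} and~\cite{bk}, the classical cusp forms have dimension~$D=2^{m-3}(k-1)-1$ and are spanned by~$\phi_1,\ldots,\phi_D$, the eigenforms of slope less than~$k-1$; this uses Coleman's theorem~\cite{coleman-classical} that such eigenforms are classical. Their slopes are distinct, so each is fixed by Galois conjugation over~$\Q_2(\chi)$, and~$a_{in}\in R$. By~(\ref{shape}), the matrix~$(a_{in})_{i,n\le D}$ is invertible over~$R$.

Write a cusp form over~$\Q_2(\chi)$ as
\[
\sum_{n\le D}x_n\phi_n=E_\kappa\sum_{i\ge1}c_if^i,\qquad c_i=w^{i-1}\sum_{n\le D}a_{in}x_n.
\]
Since~$E_\kappa\in1+qR[[q]]$ and~$f\in q+q^2\Z[[q]]$, the form lies in~$L$ exactly when every~$c_i$ lies in~$R$. If~$c_1,\ldots,c_D\in R$, then every~$x_n$ lies in~$w^{1-D}R$, and hence~$c_i\in R$ for~$i>D$ as well. So the coordinates~$(c_1,\ldots,c_D)$ identify~$L$ with~$R^D$. They identify~$L'$ with~$R\oplus wR\oplus\cdots\oplus w^{D-1}R$, and the corollary follows.\qed

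\section{Acknowledgements}

Several ideas used here come from earlier work. Changing the weight by means of~(\ref{trick}) is Coleman's device~\cite{coleman-banach}. The use of Atkin--Lehner theory in many classical weights to control one nearby weight is modelled on Liu, Wan and Xiao~\cite{lwx}; the inversion formula in Lemma~\ref{inverse} is a geometric form of the classical relation for~$U_p$ with primitive character. The gluing of forms across the supersingular annuli follows Buzzard~\cite{buzzard} and Kassaei~\cite{kassaei}. The matrix in the last section is essentially that of~\cite{kilford} and~\cite{bk}, and the study of its eigenvectors modulo the maximal ideal adapts an argument of Loeffler~\cite{loeffler}.

\end{document}
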